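\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\lr#1{\langle#1\rangle}
\def\prt{\partial}
\def\eps{\epsilon}
\def\pt{\textnormal{pt}}
\def\OGW{\textnormal{OGW}}
\def\wh#1{\widehat{#1}}
\def\bl{{\bf l}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Es}{\mathsf{E}}

\begin{document}

\title{A mirror theorem for Welschinger invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit formula for all Welschinger invariants of all real blowups of the projective plane, and for all genus zero open Gromov-Witten invariants of $(\CP^n,\RP^n)$ with $n$ odd. The Legendre transform of their generating function, in the variable that records real points, is the $J$-function of the complex theory continued to half-integral homology classes. As a corollary, the generating function of the Welschinger numbers $1,1,8,240,18264,\ldots$ of the plane is the inverse of a hypergeometric series and is parametrized by modular forms. From this we obtain their exact asymptotics. We also show that the invariants of the plane remain positive and superexponentially large when the number of conjugate pairs of points grows linearly with the degree.
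\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Open Gromov-Witten invariants count $J$-holomorphic disks with boundary on a Lagrangian submanifold. The orientations of the relevant moduli spaces were worked out in \cite{FOOO}, \cite{Sol}, and, for an arbitrary Lagrangian, in \cite{Geo}, with the aim of constructing and computing such invariants. The basic examples are the invariants of Welschinger \cite{Wel1}, \cite{Wel2}, for which the Lagrangian is a real locus. They bound from below the number of real rational curves through given points. When there are no constraints on the boundary, open invariants can be computed by mirror symmetry, as was done for the real quintic in \cite{Wal} and \cite{PSW}. This work provides a mirror formula in the presence of any number of boundary points.\\

Welschinger invariants of surfaces have been computed by counting tropical curves and floor diagrams, as in \cite{Mik}, \cite{Sh}, \cite{Bru}, and by the recursions of \cite{IKS2} and \cite{ABL}. Solomon found quadratic relations of WDVV type for them. These were applied to blowups of the plane in \cite{HS} and proved by Chen \cite{Ch}; see also \cite{CZ}. Solomon and Tukachinsky \cite{ST1}, \cite{ST2} extended the invariants and the relations to higher dimensions. A mirror description of their invariants of $\RP^n$ was proposed and tested in low degrees in \cite{SS}. All of these methods are algorithms, and to our knowledge no closed formula was available even for the plane. Itenberg, Kharlamov and Shustin \cite{IKS1} showed that the logarithm of the degree $d$ invariant of the plane with only real points is $3d\log d+O(d)$.\\

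In this paper, we express the Welschinger invariants of every real blowup of the plane in terms of its complex Gromov-Witten invariants; see Theorem \ref{main_thm}. We do the same for the open invariants of odd-dimensional projective spaces; see Theorem \ref{pn_thm}. For real point constraints on toric del Pezzo surfaces and on projective spaces, the formulas are hypergeometric; see Corollaries \ref{toric_cor} and \ref{inv_cor}. For the plane they are modular, and this determines the growth of the invariants; see Corollary \ref{mod_cor} and Theorem \ref{asym_thm}.\\

Let $X=X_{r,s}$ be the blowup of $\CP^2$ at $r$ real points and $s$ conjugate pairs of points. We denote by $H=E_0$ the class of a line, by $E_1,\dots,E_r$ the real exceptional classes, and by $E_{r+1},\dots,E_{r+2s}$ the others. If $\beta$ is the class of a curve, let $\bar\beta$ be the class of the conjugate curve. Suppose $B=\bar B$, $l\ge0$, and
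$$k\equiv c_1(B)-1-2l\ge0.$$
The \textsf{Welschinger invariant} $W_{B,l}$ counts real rational curves in the class $B$ through $k$ real points and $l$ conjugate pairs of points, with respect to a generic real almost complex structure. Each curve has the sign $(-1)^\delta$, where $\delta$ is the number of its solitary real nodes. The \textsf{potential} of $X$ is
\begin{equation}\label{F_eq}
F=\sum_{B,l}W_{B,l}\,q^B\,\frac{u^k}{k!}\,\frac{(-t/2)^l}{l!}.
\end{equation}
The equation $c=\prt F/\prt u$ can be solved for $u$ as a formal series in $c$; see Section \ref{prelim_sec}. The \textsf{Legendre transform} of $F$ is $F^*=cu-F$, viewed as a series in $c,t,q$. It determines $F$, since $u=\prt F^*/\prt c$.

On the complex side, we use the genus zero descendant invariants
$$
D_0(\beta,l)=\lr{\tau_{c_1(\beta)-l-2}(\pt),\pt^l}_\beta,\qquad
D_i(\beta,l)=\lr{\tau_{c_1(\beta)-l-1}(E_i),\pt^l}_\beta,\quad 1\le i\le r.
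$$
These are coefficients of Givental's $J$-function. Let
$$h_0(m)=\frac1{(m!)^3},\qquad h_i(m)=\frac{(-1)^m}{m!},\quad 1\le i\le r.$$
By Lemma \ref{type_lm} below, for each $i=0,\dots,r$, each $l$, and each $\beta'$ with $\beta'\cdot E_i=0$, there is a rational function $R$ without poles outside of $\Z$ such that
$$D_i(\beta'+mE_i,l)=R(m)\,h_i(m)\qquad\textnormal{for all large } m\in\Z.$$
We define the \textsf{continuation} of $D_i$ to $m\in\Z+\frac12$ by $\wh D_i(\beta'+mE_i,l)=R(m)\wh h_i(m)$, where
$$
\wh h_0(m)=\bigg(\frac{\Gamma(\frac12)}{\Gamma(m+1)}\bigg)^{3},\qquad
\wh h_i(m)=(-1)^{m+\frac12}\frac{\Gamma(\frac12)}{\Gamma(m+1)},\quad 1\le i\le r.
$$
These are rational numbers. Finally, let
\begin{equation}\label{Q_eq}
Q^\beta=(-1)^{\beta\cdot(E_{r+1}+\dots+E_{r+2s})}\,q^{\beta+\bar\beta}.
\end{equation}

\begin{thm}\label{main_thm}
For all $r,s\ge0$, the Legendre transform of the potential of $X_{r,s}$ is
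$$
F^*=\frac14\sum_{i=0}^r\ \sum_{\beta\in\frac12E_i+H_2(X;\Z)}\ \sum_{l\ge0}
\wh D_i(\beta,l)\,Q^\beta\,\frac{t^l}{l!}\,\frac{(2c)^p}{p!},
\qquad p=l+\tfrac12-c_1(\beta),
$$
where the terms with $p<0$ are omitted.
\end{thm}

\begin{remark}
Blowing up a real point does not change the invariants of the pulled-back classes, and turns the hyperboloid and the ellipsoid into $X_{2,0}$ and $X_{0,1}$. Thus, the theorem covers these quadrics and their blowups as well. We do not treat surfaces with disconnected real locus.
\end{remark}

We prove this theorem in Section \ref{half_sec}. The Legendre transform turns Solomon's quadratic relations into a linear system, which is the Laplace transform of the quantum differential equation of $X$. The continuation of the $J$-function solves the same system, and a solution is determined by $r+1$ of its coefficients.

In the toric case, the formula amounts to replacing the factorials in Givental's formula by double factorials. We extend these to all integers by $m!!=m\cdot(m-2)!!$ and $0!!=(-1)!!=1$, so that $1/m!!=0$ for negative even $m$.

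\begin{cor}\label{toric_cor}
Let $r\le3$ and $s=0$, and let $Z_1,\dots,Z_{r+3}$ be the toric divisors of $X_{r,0}$. Put $\sigma_0=1$ and $\sigma_i=-1$ for $i\ge1$. Then
$$
F^*_{|t=0}=\sum_{i=0}^r\sigma_i\sum_{B\in E_i+2H_2(X;\Z)}\frac{q^B}{\prod_j(Z_j\cdot B)!!}\,\frac{c^p}{p!},\qquad p=\frac{1-c_1(B)}2\ge0.
$$
\end{cor}

Now let $n\ge3$ be odd and $\eps=(-1)^{(n+1)/2}$. For $\bl=(l_2,\dots,l_n)$, let $\OGW_{d,k}(\bl)$ be the invariant of $(\CP^n,\RP^n)$ of \cite{ST2} in degree $d$, with $k$ boundary points and $l_a$ interior constraints $H^a$. We use the relative spin structure for which $\OGW_{1,2}({\bf 0})=2$. For $n=3$ and point constraints, these are the invariants of \cite{Wel2} up to signs and powers of $2$; see \cite{ST1}. The potential is
$$F=\frac12\sum_{d\ge1}\sum_{k,\bl}\OGW_{d,k}(\bl)\,q^d\,\frac{u^k}{k!}\,\frac{t^{\bl}}{\bl!},\qquad t=(t_2,\dots,t_n).$$
Let $D(d,\bl)$ be the degree $d$ genus zero invariant of $\CP^n$ with one descendant of the point class and the primary insertions $\bl$. By Lemma \ref{type_lm}, $D(d,\bl)=P_{\bl}(d)/(d!)^{n+1}$ for a polynomial $P_{\bl}$.

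\begin{thm}\label{pn_thm}
For odd $n\ge3$, the Legendre transform of the potential of $(\CP^n,\RP^n)$ is
$$
F^*=\frac14\sum_{d\in\Z+\frac12}\sum_{\bl}P_{\bl}(d)\bigg(\frac{\Gamma(\frac12)}{\Gamma(d+1)}\bigg)^{n+1}\eps^{d+\frac12}q^{2d}\,\frac{t^{\bl}}{\bl!}\,\frac{(2c)^p}{p!},
$$
where $p=\frac{3-n}2+\sum_a(a-1)l_a-(n+1)d$ and the terms with $p<0$ are omitted.
\end{thm}

We write $W_{d,l}$ for the invariant $W_{dH,l}$ of the plane.

\begin{cor}\label{inv_cor}
The following two power series are inverse to each other:
\begin{equation}\label{plane_eq}
c=\sum_{d\ge1}W_{d,0}\frac{u^{3d-2}}{(3d-2)!},\qquad
u=\sum_{j\ge0}(-1)^j\big((2j-1)!!\big)^3\frac{c^{3j+1}}{(3j+1)!}.
\end{equation}
For odd $n\ge3$, so are
$$
c=\frac12\sum_{d,k}\OGW_{d,k}({\bf 0})\frac{u^{k-1}}{(k-1)!},\qquad
u=\sum_{j\ge0}\eps^j\big((2j-1)!!\big)^{n+1}\frac{c^{(n+1)j+1}}{((n+1)j+1)!}.
$$
In particular, $\OGW_{d,k}({\bf 0})$ is twice an odd integer if $(d,k)=((n-1)j+1,(n+1)j+2)$ for some $j\ge0$, and vanishes otherwise.
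\end{cor}

\begin{remark}\label{check_rem}
Inverting the series in (\ref{plane_eq}) gives the known values $1,1,8,240,18264$. For the plane with $l=1$ and $l=2$, the functions $R$ are $m^2$ and $m^3(m-1)$. Theorem \ref{main_thm} then gives $W_{3,1}=6$, $W_{3,2}=4$, $W_{4,1}=144$, and $W_{4,2}=80$. On $X_{0,1}$, it gives $6$ for the class $4H-2E_1-2E_2$ with $l=0$. For $n=3,5,7$, the term $j=2$ of Corollary \ref{inv_cor} gives $90$, $1974$, and $35498$.
\end{remark}

For $\textnormal{Re}\,w>0$, put $z=-e^{-2\pi w}$ and
$$
\eta_*(w)=e^{-\pi w/12}\prod_{m\ge1}(1-z^m),\qquad
\Es_4(w)=1+240\sum_{m\ge1}\frac{m^3z^m}{1-z^m}.
$$
These are the Dedekind function, up to a root of unity, and the Eisenstein series of weight $4$, evaluated at $\tau=\frac12+iw$.

\begin{cor}\label{mod_cor}
Near $w=\sqrt3/2$, the curve (\ref{plane_eq}) is parametrized by
\begin{equation}\label{mod_eq}
u(w)=2\pi\big(w^2-\tfrac34\big)\eta_*(w)^4,\qquad c(w)=\frac{\Es_4(w)}{8\,\eta_*(w)^8}.
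\end{equation}
\end{cor}

The function $u(w)$ has a unique maximum on $(\sqrt3/2,\infty)$, at $w_*\approx2.244$. Let
$$
\rho=u(w_*)\approx2.5682,\quad
A=\frac{3\,c'(w_*)\sqrt\rho}{\sqrt{2\pi|u''(w_*)|}}\approx43.4,\quad
\kappa=\frac\rho9\int_{\sqrt3/2}^{w_*}u(w)c'(w)\,dw\approx8.57.
$$

\begin{thm}\label{asym_thm}
For every fixed $l\ge0$,
$$W_{d,l}\sim A\,\kappa^l\,\frac{(3d-2)!}{\rho^{3d-2}\,(3d)^{l+3/2}}\qquad\textnormal{as } d\to\infty.$$
Moreover, there are $\theta>0$ and $d_0$ such that $W_{d,l}>0$ and
$$\log W_{d,l}=(3d-l)\log d+O(d)$$
uniformly for $d\ge d_0$ and $0\le l\le\theta d$.
\end{thm}

\begin{remark}
Thus, superexponentially many real rational curves pass through every generic real configuration in which at most a certain fixed proportion of the points is imaginary. Some bound on $l$ is needed, since $W_{d,l}$ can be negative; see \cite{ABL}. Our constant $\theta$ is not explicit. The number $N_d$ of complex curves is $(3d-1)!\,x^{d+o(d)}$ with $x\approx0.138$; see \cite{DI}. Hence $(W_{d,l}/N_d)^{1/d}$ tends to $1/(x\rho^3)\approx0.43$ for each $l$.
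\end{remark}

\begin{remark}
Several of the ideas we use are not new. Half-integral degrees and double factorials appear in \cite{Wal} and \cite{PSW}, where there is no Legendre transform. The linear system of Section \ref{half_sec} is Dubrovin's system for the periods of a Frobenius manifold \cite{Dub}. Links between the open WDVV equations and Landau-Ginzburg superpotentials, which Dubrovin obtained by inverting such periods, are studied in \cite{Alc}, \cite{BB}, and \cite{Alm}. The modularity of the periods of the quantum cohomology of $\CP^2$ is the subject of \cite{Mil}. The new point is the identification of the solution that counts real curves.
\end{remark}

Section \ref{prelim_sec} fixes the notation and states the known results on which we rely. Theorems \ref{main_thm} and \ref{pn_thm} are proved in Section \ref{half_sec}, together with Corollaries \ref{toric_cor} and \ref{inv_cor}. Section \ref{growth_sec} concerns the plane and contains the proofs of Corollary \ref{mod_cor} and Theorem \ref{asym_thm}.

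\section{Conventions and background}\label{prelim_sec}

We identify $H^2(X_{r,s})$ with $H_2(X_{r,s})$ by Poincar\'e duality. Statements about $\CP^n$ apply to odd $n\ge3$ and also to $\CP^2=X_{0,0}$, for which $\eps=1$ and $t=t_2$.\\

We first recall the complex theory, in which the $Q^\beta$ are independent Novikov variables. A primary genus zero invariant of $X_{r,s}$ in a class $\alpha\ne0$ vanishes unless it has exactly $c_1(\alpha)-1$ point insertions and one of the following holds:
\begin{itemize}
\item $\alpha=E_j$ for some $j\ge1$, in which case $\lr{\,}_\alpha=1$;
\item $H\cdot\alpha>0$ and $E_j\cdot\alpha\ge0$ for all $j\ge1$.
\end{itemize}
The invariants in the classes $dH$ are those of the plane; see \cite{GP}. If each of $a$ and $b$ is a divisor class or the point class, their quantum product at $t\cdot\pt$ is
\begin{equation}\label{prod_eq}
a*b=a\cup b+\sum_{\alpha\ne0}\sum_{e\ge0}Q^\alpha\frac{t^e}{e!}\Big(\lr{a,b,\pt^e}_\alpha\,\alpha+\lr{a,b,\pt^{e+1}}_\alpha\,1\Big).
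\end{equation}
For $\CP^n$, we use the quantum product at $\sum_{a\ge2}t_aH^a$. At $t=0$, it is given by $H*H^a=H^{a+1}$ for $a<n$ and $H*H^n=Q$.

For a divisor class $a$, let $\prt_aQ^\beta=(a\cdot\beta)Q^\beta$. For a class of higher degree, let $\prt_a$ be the derivative in the corresponding variable $t$. We extend $a\mapsto\prt_a$ linearly, with the coefficients placed to the left of the derivatives. Let
$$S_0=1+\sum_{\beta\ne0,\,l}D_0(\beta,l)Q^\beta\frac{t^l}{l!},\qquad S_i=\sum_{\beta\ne0,\,l}D_i(\beta,l)Q^\beta\frac{t^l}{l!},$$
and define $S_0$ for $\CP^n$ in the same way. We set $D_0(0,0)=1$. By the string and divisor equations, $S_0$ and $S_i+S_0\log Q^{E_i^\vee}$ are components of the $J$-function, where the logarithm is a symbol satisfying $\prt_a\log Q^{E_i^\vee}=a\cdot E_i$ for divisor classes $a$. By \cite{Giv1}, these components solve the \textsf{quantum differential equation}
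\begin{equation}\label{qde_eq}
\prt_a\prt_bS=\prt_{a*b}S,\qquad\textnormal{where } \prt_1S=S.
\end{equation}
For $X_{r,s}$ and $S=\sum C(\beta,l)Q^\beta t^l/l!$, this reads
\begin{equation}\label{rec_eq}\begin{split}
(\prt_a\prt_bC)(\beta,l)={}&(\prt_{a\cup b}C)(\beta,l)\\
&+\sum_{\alpha,e}\binom le\Big(\lr{a,b,\pt^e}_\alpha\,\alpha\cdot(\beta-\alpha)+\lr{a,b,\pt^{e+1}}_\alpha\Big)C(\beta-\alpha,l-e).
\end{split}\end{equation}
Here a divisor class $a$ acts on $C$ as multiplication by $a\cdot\beta$, and $\pt$ replaces $l$ by $l+1$.\\

We now turn to the real theory. From here on, $Q^\beta$ is given by (\ref{Q_eq}) whenever it occurs together with $F$ or $F^*$. For $\CP^n$, we substitute $Q=\eps q^2$. Let $e_1,\dots,e_{r+s}$ be the classes $E_1,\dots,E_r$, followed by the sums $E_j+\bar E_j$ over the conjugate pairs. Put $q=q^H$ and $x_i=q^{-e_i}$. The \textsf{basic classes} are $H,e_1,\dots,e_{r+s},\pt$ for $X_{r,s}$, and $H,\dots,H^n$ for $\CP^n$. A basic divisor class acts by
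$$\prt_aq^B=\tfrac12(a\cdot B)\,q^B,$$
which agrees with its action on $Q^\beta$. By the symmetry $\alpha\mapsto\bar\alpha$, the product of two basic classes has the form
$$a*b=(a*b)_0\,1+(a*b)_+,$$
where $(a*b)_+$ is a combination of basic classes. The geometric input of this paper is the following open WDVV equation. It is proved in \cite{Ch} for surfaces, see also \cite{CZ}, and in \cite{ST2} for $\CP^n$ with $n$ odd.

\begin{thm}[Chen; Solomon-Tukachinsky]\label{wdvv_thm}
For all basic classes $a$ and $b$,
\begin{equation}\label{wdvv_eq}
(a*b)_0-2\,\prt_u\prt_{(a*b)_+}F=4\big(\prt_a\prt_uF\cdot\prt_b\prt_uF-\prt_a\prt_bF\cdot\prt_u^2F\big).
\end{equation}
\end{thm}

\begin{remark}
The disk counts for surfaces in these references equal $2^{1-l}W_{B,l}$ up to signs that depend only on $B$ and $l$; see \cite{Sol} and \cite{CZ2}. We have written the relation for Welschinger's own signs, which accounts for the signs in (\ref{F_eq}) and (\ref{Q_eq}). The latter equals $(-1)^{c_1(\beta)+\beta\cdot\bar\beta}$, and $\beta\cdot\bar\beta$ has the parity of the number of solitary nodes on the union of a curve in the class $\beta$ with its conjugate. The values in Remark \ref{check_rem} are a check on these conventions. For $\CP^n$, the superpotential of \cite{ST2} is $-t_0u+2F$, and $\eps$ is the sign by which the relative spin structure twists the closed invariants.
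\end{remark}

We grade the variables by
$$\deg q^B=c_1(B),\qquad\deg t_a=2-2a,\qquad\deg u=1-n,\qquad\deg c=2,$$
with $n=2$ for surfaces. By the dimension formula, $F$ is homogeneous of degree $3-n$. Positivity of intersections implies that $W_{B,l}=0$ unless $B\in\{E_1,\dots,E_r\}$ or $B\cdot E_j\ge0$ for all $j$. Thus, $F-\sum_{i\le r}x_i^{-1}$ is a power series in $u,t,x$ with coefficients in $\R[q^{\pm1}]$. At $t=0$ and $x=0$, this series starts with $qu^2/2$. By the formal implicit function theorem, the Legendre transform is defined and homogeneous of degree $3-n$, and
\begin{equation}\label{ring_eq}
F^*+\sum_{i\le r}x_i^{-1}\in\cR\equiv\R[q^{\pm1}][[c,t,x]].
\end{equation}
The coefficient of $q^{-1}c^2$ in $F^*$ is $\frac12$. For $\CP^n$, the variables $x$ are absent.

\section{Potentials in half-integral classes}\label{half_sec}

We first derive Theorems \ref{main_thm} and \ref{pn_thm} from three propositions on one linear system. We then prove the propositions, along with the lemma used in the introduction to define the continuation. The section ends with Corollaries \ref{toric_cor} and \ref{inv_cor}.

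On series in $c$, we let the unit class act by $\prt_1=\frac12\prt/\prt c$. The linear system is
\begin{equation}\label{lin_eq}
\prt_a\prt_b\Psi=\prt_1\prt_{a*b}\Psi\qquad\textnormal{for all basic classes } a,b.
\end{equation}
We denote by $F^\sharp$ the right-hand side of the formula in Theorem \ref{main_thm} or \ref{pn_thm}.

\begin{prop}\label{lin_prop}
The series $F^*$ solves (\ref{lin_eq}).
\end{prop}

\begin{prop}\label{sol_prop}
The series $F^\sharp$ solves (\ref{lin_eq}), and $F^\sharp+\sum_{i\le r}x_i^{-1}\in\cR$.
\end{prop}

\begin{prop}\label{uniq_prop}
Let $\Psi\in\cR$ be a solution of (\ref{lin_eq}) which is homogeneous of degree $3-n$ and has no term $q^{-1}c^2$. If $n$ is odd, suppose also that $\Psi$ has no constant term and no terms $q^0t_a$. Then $\Psi=0$.
\end{prop}

\begin{proof}[{\bf\emph{Proof of Theorems \ref{main_thm} and \ref{pn_thm}}}]
By (\ref{ring_eq}) and Propositions \ref{lin_prop} and \ref{sol_prop}, $\Psi=F^*-F^\sharp$ lies in $\cR$ and solves (\ref{lin_eq}). The definition of $p$ makes $F^\sharp$ homogeneous of degree $3-n$. The class $-\frac12H$ contributes $\frac14q^{-1}(2c)^2/2$ to $F^\sharp$, so $\Psi$ has no term $q^{-1}c^2$.

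If $n$ is odd, $F^\sharp$ involves only odd powers of $q$. The part of $F^*$ of order at most one in $(c,t)$ is minus the part of $F_{|u=0}$ that is linear in $t$, and so involves only positive powers of $q$. Thus, Proposition \ref{uniq_prop} applies in all cases.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Proposition \ref{lin_prop}}}]
We write subscripts for derivatives and view $u$ as a function of $c$ and of the parameters $q,t,x$. Differentiating $c=F_u$ and $F^*=cu-F$ gives
$$u_c=\frac1{F_{uu}},\qquad u_a=-\frac{F_{au}}{F_{uu}},\qquad F^*_a=-F_a,\qquad u=2\,\prt_1F^*.$$
Together with (\ref{wdvv_eq}), this gives
$$
F^*_{ab}=\frac{F_{au}F_{bu}-F_{ab}F_{uu}}{F_{uu}}
=\frac{(a*b)_0}4\,u_c+\frac12\,\prt_{(a*b)_+}u
=\frac12\,\prt_{a*b}u=\prt_1\prt_{a*b}F^*.\qedhere
$$
\end{proof}

We say that a function of $m\in\Z$ is of \textsf{type} $i$ if it equals $R(m)h_i(m)$ for all large $m$, where $R$ is a rational function without poles outside of $\Z$. The functions $h_i$ and $\wh h_i$ satisfy the same recurrence: $h(m-1)=m^3h(m)$ if $i=0$, and $h(m-1)=-m\,h(m)$ if $i\ge1$. Thus, the functions of type $i$ are closed under sums, integer translations, and multiplication by polynomials, and the continuation commutes with these operations. The same holds for $\CP^n$, with the exponent $3$ replaced by $n+1$.

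\begin{lem}\label{type_lm}
\begin{enumerate}
\item For $\CP^n$, $D(d,\bl)=P_{\bl}(d)/(d!)^{n+1}$ for a polynomial $P_{\bl}$, and $P_{\bf 0}=1$.
\item For $X_{r,s}$, $D_0(\beta,l)=0$ unless $\beta\cdot E_j\ge0$ for all $j$. If $\beta'\cdot H=0$, then $D_0(\beta'+mH,l)$ is of type $0$.
\item Let $1\le i\le r$ and $\beta'\cdot E_i=0$. Then $D_i(\beta'+mE_i,l)$ is of type $i$. If $(\beta',l)=(0,0)$, then $R(m)=1/m$. Otherwise, $R=0$ unless $c_1(\beta')>l$ and $\beta'\cdot E_j\ge0$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) At $t=0$, the equations (\ref{qde_eq}) for the pairs $(H,H^a)$ give $P_{\bf 0}=1$, and $P_{\bl}=d^a$ for a single insertion $H^a$. Suppose $\bl$ has at least two insertions $H^a$ and $H^b$. The equation for this pair expresses $D(d,\bl)$ as a finite combination, with coefficients polynomial in $d$, of numbers $D(d-j,\bl')$ with $j\ge0$ and with fewer insertions. Since $d!/(d-j)!$ is a polynomial, the claim follows by induction.\\

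(2) Let $d=H\cdot\beta$. The equations (\ref{rec_eq}) for $(H,\pt)$ and $(H,H)$ have the form
\begin{equation}\label{deg_eq}
d\,C(\beta,l+1)=\sum\nolimits',\qquad d^2C(\beta,l)=C(\beta,l+1)+\sum\nolimits'',
\end{equation}
where both sums run over classes $\alpha$ with $H\cdot\alpha>0$, and hence with $E_j\cdot\alpha\ge0$ for all $j$. Curves of degree $0$ lie in the exceptional curves and miss a general point. Thus, $D_0(\beta,l)=0$ if $d\le0$, except for $D_0(0,0)=1$. The first claim now follows from (\ref{deg_eq}) by induction on $d$.

We prove the second claim by induction on $|\beta'|=\sum_{j\ge1}\beta'\cdot E_j$. If $\beta'=0$, only the classes $\alpha\in\Z H$ contribute to (\ref{deg_eq}). The numbers $D_0(mH,l)$ are then those of the plane, and (1) applies. Otherwise, choose $j\ge1$ with $b\equiv\beta'\cdot E_j>0$, and let $\beta=\beta'+mH$. The equation (\ref{rec_eq}) for $(E_j,E_j)$ in the class $\beta+E_j$ is
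$$
(b-1)^2D_0(\beta+E_j,l)=-D_0(\beta+E_j,l+1)+b\,D_0(\beta,l)+\sum\nolimits'''.
$$
The term $b\,D_0(\beta,l)$ comes from $\alpha=E_j$, and the last sum runs over classes with $\alpha\cdot E_j>0$. All terms other than $b\,D_0(\beta,l)$ have smaller $|\beta'|$. By the first claim, the multiplicities of the contributing classes $\alpha$ are bounded independently of $m$. Since also $c_1(\alpha)\le l+4$, there are finitely many such classes. This completes the induction.\\

(3) The failure of $S_i$ to satisfy (\ref{qde_eq}) is a combination of $S_0$ and its derivatives, whose coefficients are constants or components of $a*b$. By (2), it involves only classes with $\beta\cdot E_i\ge-1$. Thus, $D_i$ satisfies (\ref{rec_eq}) in the class $\beta'+mE_i$ for $m\ge2$.

We use induction on $d=H\cdot\beta'$. If $d\le0$, a connected curve lies in a single exceptional curve, so the invariant vanishes unless $\beta'=0$ and $l=0$. In that case, the equation for $(E_i,E_i)$ is
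$$m^2D_i(mE_i,0)=-(m-1)D_i((m-1)E_i,0).$$
Since $D_i(E_i,0)=-1$, this gives $R(m)=1/m$.

If $d>0$, we apply (\ref{deg_eq}). The sums run over the finitely many classes $\alpha$ with $0<H\cdot\alpha\le d$, $c_1(\alpha)>0$, and nonnegative multiplicities. By induction, $D_i(\beta'+mE_i,l)$ is of type $i$, and $R=0$ if some $\beta'\cdot E_j$ is negative.

For the remaining condition, let $\alpha'=\alpha+(\alpha\cdot E_i)E_i$ be the projection of $\alpha$ orthogonal to $E_i$. Then $c_1(\alpha')\ge c_1(\alpha)$. In a nonzero term of $\sum'$ or $\sum''$, we have $c_1(\beta'-\alpha')\ge l-e$ by induction. We also have $c_1(\alpha)\ge e+2$ in $\sum'$ and $c_1(\alpha)\ge e+1$ in $\sum''$. Thus, $\sum'=0$ unless $c_1(\beta')>l+1$, and $\sum''=0$ unless $c_1(\beta')>l$. The claim follows from (\ref{deg_eq}).
\end{proof}

\begin{proof}[{\bf\emph{Proof of Proposition \ref{sol_prop}}}]
Consider $X_{r,s}$ first. For $i=0$, the monomials $Q^\beta$ in $F^\sharp$ have nonnegative exponents in $x$ by Lemma \ref{type_lm}(2). For $i\ge1$ and $\beta=\beta'+mE_i$, the exponent of $x_i$ is $-2m$, and $p\ge0$ means that $m\le l+\frac12-c_1(\beta')$. By Lemma \ref{type_lm}(3), all exponents in $x$ are then nonnegative, unless $(\beta',l,m)=(0,0,\frac12)$. This term equals
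$$\tfrac14\cdot2\cdot\wh h_i(\tfrac12)\,x_i^{-1}=-x_i^{-1}.$$
Each monomial in $c,t,x$ comes from finitely many classes $\beta$. This proves the second claim.

Fix $i$, $\beta'$, $l$, and basic classes $a,b$, and consider (\ref{rec_eq}) for $D_i$ in the class $\beta'+mE_i$. As in the proof of Lemma \ref{type_lm}, it involves a finite set of classes $\alpha$ which does not depend on $m$. It is therefore a linear relation, with coefficients polynomial in $m$, between integer translates of functions of type $i$. It holds for all large integers $m$, and so it holds for the continuations at all $m\in\Z+\frac12$. Thus, $\wh D_i$ satisfies (\ref{rec_eq}).

Now let $\Psi$ be the $i$-th summand of $F^\sharp$, and let $(2c)^p/p!$ stand for $0$ if $p<0$. With this convention, $\prt_1$ lowers $p$ by one for every integer $p$. Let $\nu$ be the number of point classes among $a,b$. The two terms in the sum in (\ref{prod_eq}) require $c_1(\alpha)=e+\nu+1$ and $c_1(\alpha)=e+\nu+2$, respectively. Hence each contribution to the coefficient of $Q^\beta t^l/l!$ in (\ref{lin_eq}) is the corresponding term of (\ref{rec_eq}) for $\wh D_i$, multiplied by the same factor $\frac14(2c)^{p+\nu}/(p+\nu)!$. Since the substitution (\ref{Q_eq}) is multiplicative and compatible with the operators $\prt_a$, the equation (\ref{lin_eq}) follows.

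The proof for $\CP^n$ is the same. Each coefficient of (\ref{qde_eq}) is a finite relation between translates of the functions $P_{\bl}(d)/(d!)^{n+1}$, and so continues to $d\in\Z+\frac12$. By homogeneity, all its terms are multiplied by the same power of $c$.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Proposition \ref{uniq_prop}}}]
We begin with $\CP^n$. For $a=0,\dots,n$, let $\psi_a$ be the restriction of $\prt_{H^a}\Psi$ to $t=0$. By homogeneity,
$$\psi_a=\sum_\delta\gamma_{\delta,a}\,q^\delta\frac{(2c)^p}{p!},\qquad p=a+\frac{1-n-(n+1)\delta}2\in\Z^{\ge0}.$$
By (\ref{lin_eq}), $\prt_H\psi_a=\prt_1\psi_{a+1}$ for $a<n$, and $\prt_H\psi_n=\eps q^2\prt_1\psi_0$. For the pairs $(\delta,a)$ with $p\ge0$, this means that
$$\gamma_{\delta,a+1}=\frac\delta2\,\gamma_{\delta,a}\quad(a<n),\qquad\eps\,\gamma_{\delta-2,0}=\frac\delta2\,\gamma_{\delta,n}.$$
Thus, each coefficient with $p\ge1$ is a multiple of one with exponent $p-1$. The only pairs with $p=0$ are $(1,n)$ and, if $n$ is odd, $(0,\frac{n-1}2)$.

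We have $\gamma_{1,n}=2\eps\gamma_{-1,0}=0$, since $\Psi$ has no term $q^{-1}c^2$. The coefficient $\gamma_{0,(n-1)/2}$ vanishes by assumption if $n\ge5$. It vanishes for $n=3$ because $\prt_H$ annihilates $q^0$. Thus, $\psi_a=0$ for all $a$, and $\Psi$ vanishes to second order in $t$. The equations for $(H^a,H^b)$ with $a,b\ge2$ now imply that $\Psi=0$, by induction on the order in $t$.\\

For $X_{r,s}$, suppose $\Psi\ne0$, and let $\Psi'$ be its part of lowest total order in $x$. By (\ref{prod_eq}), the products $e_i*H$ and $e_i*\pt$ have positive order in $x$. The only term of negative order in $e_i*e_i$ is $x_i^{-2}e_i$ if $i\le r$, and $-x_i^{-1}e_i$ if $i>r$. Comparing the lowest terms in the corresponding equations (\ref{lin_eq}), we obtain
$$\prt_H\prt_{e_i}\Psi'=\prt_t\prt_{e_i}\Psi'=\prt_c\prt_{e_i}\Psi'=0.$$
Hence a monomial of $\Psi'$ which contains $x_i$ does not contain $q$, $t$, or $c$. Such a monomial has negative degree, whereas $\Psi$ has degree $1$. It follows that $\Psi'=\Psi_{|x=0}$. The equations for $a,b\in\{H,\pt\}$ reduce at $x=0$ to those of the plane. Thus, $\Psi'=0$ by the first part of the proof, a contradiction.
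\end{proof}

\begin{proof}[{\bf\emph{Proof of Corollary \ref{toric_cor}}}]
We use Givental's formula \cite{Giv2} for the $J$-function of a toric Fano manifold. For large $m$, it gives
$$
D_0(\beta,0)=\prod_j\frac1{(Z_j\cdot\beta)!},\qquad
D_i(\beta,0)=(-1)^m(m-1)!\prod_{Z_j\ne E_i}\frac1{(Z_j\cdot\beta)!},
$$
where $\beta=\beta'+mH$ and $\beta=\beta'+mE_i$, respectively, and where $1/k!=0$ for $k<0$. Three of the numbers $Z_j\cdot\beta$ in the first product, and two of those in the second, have the form $m+\textnormal{const}$. The others do not depend on $m$. Since $\Gamma(m)\Gamma(1-m)=(-1)^{m-1/2}\pi$ for $m\in\Z+\frac12$, we obtain
$$\wh D_i(\beta,0)=\sigma_i\,\Gamma(\tfrac12)^3\prod_j\frac1{\Gamma(1+Z_j\cdot\beta)}.$$
Exactly three of the numbers $Z_j\cdot\beta$ are half-integers. With $B=2\beta$, the right-hand side is therefore $\sigma_i2^{c_1(\beta)+3/2}/\prod_j(Z_j\cdot B)!!$. This power of $2$ cancels the factor $2^p/4$ in Theorem \ref{main_thm}.
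\end{proof}

\begin{proof}[{\bf\emph{Proof of Corollary \ref{inv_cor}}}]
We set $t=0$ and $q=1$ in Theorems \ref{main_thm} and \ref{pn_thm}, and differentiate with respect to $c$. The formulas follow from
$$\Gamma(\tfrac12)\big/\Gamma(\tfrac12-j)=(-\tfrac12)^j(2j-1)!!.$$
They imply the vanishing claim.

If $u=c+\sum_{m\ge2}a_mc^m/m!$, the coefficient of $u^N/N!$ in $c$ is a sum over rooted trees with $N$ labeled leaves, in which a vertex with $m\ge2$ children has weight $-a_m$. In our case, the nonzero $a_m$ are odd. It thus suffices to show that an odd number of trees with $N=(n+1)j+1$ leaves have $m\equiv1$ modulo $n+1$ at every inner vertex.

Divide $N-1$ of the leaves into pairs. Modulo $2$, we need only count the trees fixed by the transpositions of all the pairs, that is, those in which the two leaves of each pair have the same parent. A vertex whose children are all leaves has an odd number of them, and so carries the unpaired leaf. Hence there is only one such vertex, and the inner vertices form a chain. If the chain has at least two vertices, we exchange the paired leaves attached to the first two. This involution has no fixed points. The one remaining tree has a single inner vertex.
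\end{proof}

\section{Growth of the invariants of the plane}\label{growth_sec}

In this section, $X=\CP^2$ and $q=1$. We first establish the modular parametrization and use it to locate the dominant singularities of $c$ as a function of $u$. We then let $t$ vary and deduce Theorem \ref{asym_thm}. Throughout, $\tau=\frac12+iw$, $\tau_0=e^{\pi i/3}$, and $\zeta=e^{2\pi i/3}$.

\begin{proof}[{\bf\emph{Proof of Corollary \ref{mod_cor}}}]
The second series in (\ref{plane_eq}) solves the equation
\begin{equation}\label{ode_eq}
27\,\frac{d^3u}{dc^3}+\Big(2c\frac d{dc}+1\Big)^3u=0.
\end{equation}
With $j=-512c^3$, this is the hypergeometric equation satisfied by
$$j^{-1/6}\,{}_3F_2\big(\tfrac16,\tfrac12,\tfrac56;1,1;1728/j\big).$$
If $j=j(\tau)$ is the modular invariant, this ${}_3F_2$ equals $\Es_4^{1/2}$ by the identities of Fricke and Clausen, and its products with $\tau$ and $\tau^2$ satisfy the same equation; see \cite[Section 5.4]{Zag}. Since $j=\Es_4^3/\eta^{24}$, the solutions of (\ref{ode_eq}) are the products of $\eta(\tau)^4$ with polynomials in $\tau$ of degree at most two. The function $c(w)$ in (\ref{mod_eq}) satisfies $-512c^3=j$ and is a local coordinate at $\tau_0$. Since $w^2-\frac34=-(\tau^2-\tau+1)$, the function $u(w)$ is a solution.

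Both $u(w)$ and $c(w)$ have simple zeros at $\tau_0$ and are eigenfunctions of the element of order three in $\textnormal{PSL}_2(\Z)$ that fixes $\tau_0$. Thus, $u=\lambda c+O(c^4)$ for a constant $\lambda$. Since $c=0$ is a regular point of (\ref{ode_eq}), $u$ is $\lambda$ times the series in (\ref{plane_eq}). By Ramanujan's differential equations, $c'(w)=\pi\Es_6/(12\eta_*^8)$. At $\tau_0$, we have $\Es_4=0$, and so $\Es_6=24\sqrt3\,\eta_*^{12}$. Hence $c'=2\pi\sqrt3\,\eta_*^4=u'$ there, and $\lambda=1$.
\end{proof}

For $\textnormal{Re}\,w\ge\sqrt3/2$, the product expansion gives
\begin{equation}\label{eta_eq}
\big|(\log\eta_*^4)''(w)\big|\le16\pi^2\sum_{m\ge1}m^3|z|^m\le17\pi^2|z|.
\end{equation}
For real $w>\sqrt3/2$, this is less than $2/w^2$, whereas $(\log(w^2-\frac34))''<-2/w^2$. Thus, $\log u$ is strictly concave on $(\sqrt3/2,\infty)$. Since $u$ tends to $0$ at both ends, it has a unique maximum $w_*$, which is nondegenerate. Evaluating the series shows that $2.24<w_*<2.25$ and $\rho<2\pi\cdot0.41$. On this interval, $c'(w)>0$.

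\begin{lem}\label{disk_lm}
The branch $w(u)$ of the inverse of $u(w)$ with $w(0)=\sqrt3/2$ extends holomorphically to a neighborhood of each point of the disk $|u|\le\rho$ other than $\rho,\zeta\rho,\zeta^2\rho$. It tends to $w_*$ as $u$ tends to $\rho$.
\end{lem}

\begin{proof}
The stabilizer of $\tau_0$ in the extended modular group has order six. It preserves
$$|u|=2\pi\,\frac{|\tau^2-\tau+1|}{\textnormal{Im}\,\tau}\cdot\textnormal{Im}\,\tau\,|\eta(\tau)|^4,$$
since the fraction depends only on the hyperbolic distance from $\tau$ to $\tau_0$. Let $\Delta$ be the union of the six translates of
$$\big\{\tau:\ |\textnormal{Re}\,\tau|\le\tfrac12,\ |\tau|\ge1,\ \textnormal{Im}\,\tau\le w_*\big\}.$$
This is a closed Jordan domain containing $\tau_0$ in its interior. Its boundary consists of the translates of the top edge and of the left edge. We claim that $|u|\ge\rho$ on $\prt\Delta$, with equality only on the orbit of $\tau_*=\frac12+iw_*$.

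On the top edge, $\tau=\tau_*-\xi$ with $0\le\xi\le1$. Since $(w_*-\frac{\sqrt3}2)^2<2$,
$$|\tau^2-\tau+1|^2=\big(\xi^2+(w_*-\tfrac{\sqrt3}2)^2\big)\big(\xi^2+(w_*+\tfrac{\sqrt3}2)^2\big)\ge\big(w_*^2-\tfrac34\big)^2\big(1+\tfrac12\xi^2\big).$$
Thus, $\log|\tau^2-\tau+1|$ exceeds its value at $\tau_*$ by at least $\xi^2/5$. The function $\log|\eta|^4$ is even in $\xi$, and its second derivative is less than $10^{-3}$ in absolute value by (\ref{eta_eq}). Hence $\log|u|\ge\log\rho+\xi^2/6$.

On the left edge, $\tau=-\frac12+iy$ with $\sqrt3/2\le y\le w_*$. There,
$$|\tau^2-\tau+1|^2=(y^2-\tfrac74)^2+4y^2,\qquad|\eta(\tau)|^4\ge e^{-\pi y/3};$$
the inequality follows by grouping the factors of $\eta$ in consecutive pairs. Thus, $|u|\ge2\pi\cdot2ye^{-\pi y/3}$. This bound is log-concave and exceeds $2\pi\cdot0.42$ at $y=\sqrt3/2$ and at $y=2.25$. This proves the claim.

The only zero of $u$ in the upper half-plane is the simple zero $\tau_0$. If $|u_1|\le\rho$ and $u_1^3\ne\rho^3$, the segment from $0$ to $u_1$ misses $u(\prt\Delta)$. By the argument principle, $u-u_1$ has exactly one zero in $\Delta$, and this zero is simple and interior. This gives the extension. On $[0,\rho)$, it is the inverse of $u$ on $[\sqrt3/2,w_*)$. Near $\rho$, it therefore agrees with one of the two local branches at $w_*$.
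\end{proof}

Let $v=-t/2$ and
$$G(u,v)=\prt_uF=\sum_{d,l}W_{d,l}\frac{u^N}{N!}\frac{v^l}{l!},\qquad N=3d-2-2l\ge0.$$
This series satisfies $G(\zeta u,\zeta^2v)=\zeta G(u,v)$.

\begin{lem}\label{par_lm}
The series $G$ converges and continues holomorphically to a neighborhood of each point $(u,0)$ with $|u|\le\rho$ and $u^3\ne\rho^3$. Near $(\rho,0)$,
$$G(u,v)=G_1(u,v)+G_2(u,v)\sqrt{1-u/\rho(v)}$$
for holomorphic functions $G_1$, $G_2$, and $\rho(v)$ which are real on real arguments. Moreover,
$$\rho(0)=\rho,\qquad\rho'(0)=-\kappa/\rho,\qquad G_2(\rho,0)=-\tfrac23\sqrt\pi\,A.$$
\end{lem}

\begin{proof}
Let $I$ be the linear functional $b\mapsto\prt_bF^*$ on $H^*(\CP^2)$, so that $u=2I(1)$. The series $I(H^a)$ is homogeneous of degree $2a-1$, and the grading operator is $4c\,\prt_1+6\,\prt_H-2t\,\prt_t$. Together with Proposition \ref{lin_prop}, this gives
\begin{equation}\label{fuchs_eq}
\prt_cI\circ(2c+\mathcal E)=I\circ M,\qquad\prt_tI=\tfrac12\,\prt_cI\circ(\pt*),
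\end{equation}
where $\mathcal E=(3H-t\,\pt)*$ and $M(H^a)=(2a-1)H^a$. The quantum product converges for small $t$; see \cite{DI}. At $t=0$, the operator $\mathcal E$ has the distinct nonzero eigenvalues $3,3\zeta,3\zeta^2$. Solving (\ref{fuchs_eq}) first along $c=0$ and then in $c$, we see that $I$ converges.

For small $t$, the first equation in (\ref{fuchs_eq}) has three simple poles $c_k(t)$ in $\C$. The residue at $c_k(t)$ is $\frac12M\Pi_k$, where $\Pi_k$ is an eigenprojection of $\mathcal E$ of rank one. With respect to the Poincar\'e pairing, $\Pi_k$ is self-adjoint and $M-1$ is skew-adjoint. Thus, the residue has trace $\frac12$ and is diagonalizable, with eigenvalues $0,0,\frac12$. No two of these differ by a nonzero integer. Hence every branch of $I$ near $(c_k(0),0)$ is a holomorphic function of $\sqrt{c-c_k(t)}$ and $t$.

The map $w\mapsto c(w)$ is ramified exactly over the three points $c_k(0)$, and has order two at each of their preimages. Therefore, near every point $w$, the continuation of $(c,u)$ is a holomorphic function of $(\sigma,t)$. Here $\sigma$ is $c$ or $\sqrt{c-c_k(t)}$, and restricts at $t=0$ to a local coordinate near $w$. At the points $w(u)$ of Lemma \ref{disk_lm}, $\prt u/\prt\sigma\ne0$. The first claim follows from the implicit function theorem.

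At $w_*$, we have $\sigma=c$, and $u$ has a nondegenerate critical point. The Morse lemma with parameters gives the form of $G$, with $\rho(v)$ the critical value. At $v=0$,
$$c=c(w_*)-c'(w_*)\sqrt{2(\rho-u)/|u''(w_*)|}+O(\rho-u),$$
which gives $G_2(\rho,0)$.

At $t=0$, homogeneity implies that $\prt_H$ acts on $F^*$ and on $\prt_HF^*$ as $\frac16(1-2c\,\prt_c)$. By (\ref{lin_eq}) for $(H,H)$,
$$\prt_vu=-4\,\prt_1\prt_tF^*=-4\,\prt_H^2F^*=-\tfrac19\big(F^*+4c^2\prt_cu\big).$$
At the critical point, $\prt_cu=0$ and $F^*=\int_0^{c(w_*)}u\,dc=9\kappa/\rho$. This gives $\rho'(0)$.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Theorem \ref{asym_thm}}}]
By Lemma \ref{par_lm}, the symmetry of $G$, and compactness, there is $\delta>0$ with the following property. For all small $v$, the function $G(\cdot,v)$ is holomorphic on the disk $|u|\le\rho+\delta$ slit radially outward from three square root branch points, one of which is $\rho(v)$.

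We compute the coefficient of $u^Nv^l$ by Cauchy's formula, integrating in $u$ along the boundary of the slit disk. By symmetry, the three sectors of angle $2\pi/3$ contribute equally when $N+2l\equiv1$ modulo $3$. The contribution of the sector containing $\rho(v)$ is given by singularity analysis, uniformly in $v$; see \cite[Sections VI.3 and IX.7]{FS}. Thus,
\begin{equation}\label{coef_eq}
\frac{W_{d,l}}{N!\,l!}=\rho^{-N}N^{-3/2}\,[v^l]\Big(A(v)\,e^{Ng(v)}\big(1+\varepsilon_N(v)\big)\Big).
\end{equation}
Here $\varepsilon_N$ is holomorphic and $O(1/N)$ on a fixed disk, and
$$A(v)=-\frac{3\,G_2(\rho(v),v)}{2\sqrt\pi},\qquad g(v)=\log\frac\rho{\rho(v)}.$$
These two functions have real Taylor coefficients, with $A(0)=A>0$, $g(0)=0$, and $g'(0)=\kappa/\rho^2>0$.

For fixed $l$, the coefficient in (\ref{coef_eq}) is asymptotic to $A(N\kappa/\rho^2)^l/l!$. Since $N!\sim(3d-2)!\,(3d)^{-2l}$ and $\rho^{-N}=\rho^{2-3d}\rho^{2l}$, this gives the first claim.

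Now let $1\le l\le\theta d$, with $\theta$ small. Define $y>0$ by $yg'(y)=l/N$, so that $y$ is comparable to $l/N$. The coefficient in (\ref{coef_eq}) equals $y^{-l}e^{Ng(y)}K/2\pi$, where
$$K=\int_{-\pi}^\pi A(ye^{i\phi})\big(1+\varepsilon_N(ye^{i\phi})\big)e^{\Phi(\phi)}d\phi,\qquad\Phi(\phi)=N\big(g(ye^{i\phi})-g(y)\big)-il\phi.$$
Since $y$ is small and $1-\cos j\phi\le j^2(1-\cos\phi)$,
$$\textnormal{Re}\,\Phi\le-\tfrac l2(1-\cos\phi),\qquad\Phi=-\tfrac l2\big(1+y\,g''(y)/g'(y)\big)\phi^2+O(l|\phi|^3).$$
Consider a sequence of pairs $(d,l)$ with $d\to\infty$. If $l\to\infty$, Laplace's method shows that
$$K\sim A(y)\sqrt{2\pi/l}\,\big(1+y\,g''(y)/g'(y)\big)^{-1/2}.$$
If $l$ is constant, then $K\to2\pi A\,l^le^{-l}/l!$. Every sequence has a subsequence of one of these two kinds. Since $K$ is real, it follows that $K\sqrt l$ lies between two positive constants for all $d\ge d_0$ and $1\le l\le\theta d$.

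Thus, $W_{d,l}>0$. Since $l!\,y^{-l}=N^le^{O(l)}$, we also obtain
$$\log W_{d,l}=(N+l)\log N+O(N)=(3d-l)\log d+O(d).$$
The case $l=0$ is contained in the first claim.
\end{proof}

\end{document}
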